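\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lip}{\operatorname{Lip}}
\renewcommand{\div}{\operatorname{div}}

\title[The best Calder\'on--Zygmund constant for the $p$-Laplacian]{The best constant in the $L^r$-Calder\'on--Zygmund estimate for the $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

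\begin{document}

\begin{abstract}
Let $p>1$ and $r>\max\{p-1,1\}$. We determine the smallest $\Lambda$ such that
\[
\int_\Omega|\nabla u|^r\le\Lambda\int_\Omega|f|^{\frac r{p-1}}
\]
whenever $\div(|\nabla u|^{p-2}\nabla u)=\div(f)$ in a bounded convex domain $\Omega$ and $u=0$ on $\partial\Omega$. It is the value of an explicit finite-dimensional maximization problem, and it is the same in all dimensions $n\ge2$, for equations and for systems. It is finite exactly when $r$ lies strictly above the threshold of Schikorra's counterexample to Iwaniec's conjecture. We also find its exact asymptotics at both ends of this range.
\end{abstract}

\maketitle

\section{Introduction}

The basic problem of nonlinear Calder\'on--Zygmund theory is to decide whether solutions of
\begin{equation}\label{eq:pde}
\begin{cases}
\div(|\nabla u|^{p-2}\nabla u)=\div(f)&\text{in }\Omega\subset\R^n,\\
u=0&\text{on }\partial\Omega
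\end{cases}
\end{equation}
satisfy
\begin{equation}\label{eq:cz}
\int_\Omega|\nabla u|^r\le\Lambda\int_\Omega|f|^{\frac r{p-1}}.
\end{equation}
For $r=p$ this is the energy estimate, with $\Lambda=1$. The following prediction goes back to \cite{I83}.

\begin{conjecture}[Iwaniec]\label{conj}
Let $\Omega$ be the unit ball $\B^n$. For every $r>\max\{p-1,1\}$ there is a finite $\Lambda$ such that \eqref{eq:cz} holds for all solutions $u\in W^{1,p}_0\cap W^{1,r}_0$ of \eqref{eq:pde}.
\end{conjecture}

The estimate is true for $r\ge p$, see \cite{I83,DM93,KZ01}, and for $r$ slightly below $p$, see \cite{IS94}. Colombo and Tione \cite{CT22} disproved a related conjecture of Iwaniec and Sbordone on very weak solutions. Building on their construction, Schikorra \cite{S24} disproved Conjecture~\ref{conj}. He showed that on $\B^2$ no finite $\Lambda$ is admissible if $\max\{p-1,1\}<r<\bar q$, where
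\begin{equation}\label{eq:qbar}
\bar q:=\sup_{b>0}q(b),\qquad q(b):=\frac{p-1}{b^{p-1}+1}+\frac b{b+1}.
\end{equation}
This range is nonempty exactly when $p\ne2$, and he asked whether $\bar q$ is sharp. For counterexamples concerning operators of linear growth see \cite{SV26}.

Here we decide, for every $p$, every $r$ and \emph{every $\Lambda$}, whether \eqref{eq:cz} holds. Throughout, $1<p<\infty$, $r>\max\{p-1,1\}$, and
\[
A(z):=|z|^{p-2}z,\qquad \gamma:=r-p+1,\qquad \sigma:=\frac r{p-1},\qquad \sigma':=\frac r\gamma,\qquad \e:=(1,0)\in\R^2.
\]
The exponents $\sigma$ and $\sigma'$ are H\"older conjugate. Matrices carry the Hilbert--Schmidt norm and inner product. Define
\begin{equation}\label{eq:Lambda}
\Lambda_{p,r}:=\sup\frac{\sum_{i=1}^m\lambda_i\,|\e-\xi^i|^r}{\sum_{i=1}^m\lambda_i\,\big|A(\e-\xi^i)-\kappa(\e-\eta^i)\big|^{\sigma}}\in(0,\infty],
\end{equation}
where the supremum is over $m\in\mathbb N$, $\kappa\in\R$, $\lambda_i\ge0$ and $\xi^i,\eta^i\in\R^2$ with
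\begin{equation}\label{eq:constraints}
\xi^i\cdot\eta^i=0,\qquad\sum_i\lambda_i=1,\qquad\sum_i\lambda_i\,\xi^i\cdot\e=\frac1r,\qquad\sum_i\lambda_i\,\eta^i\cdot\e=\frac{p-1}r.
\end{equation}
The numerator is at least $(1-1/r)^r$, and a vanishing denominator gives the value $\infty$. It suffices to take $m=3$. Indeed, for fixed $\kappa,\xi^i,\eta^i$ the quotient is maximal at a vertex of the polytope of admissible weights, and a vertex has at most three nonzero entries.

\begin{theorem}\label{th:main}
Let $n\ge2$, $N\ge1$, and let $\Omega\subset\R^n$ be a bounded convex domain.
\begin{enumerate}
\item[(i)] For every $0<\Lambda<\Lambda_{p,r}$ there are a Lipschitz map $u:\Omega\to\R^N$ and a bounded $f:\Omega\to\R^{N\times n}$ which solve \eqref{eq:pde} and violate \eqref{eq:cz}.
\item[(ii)] $\Lambda_{p,r}<\infty$ if and only if $r>\bar q$.
\item[(iii)] Let $r>\bar q$. If $u\in W^{1,r}_0(\Omega,\R^N)$ and $f\in L^\sigma(\Omega,\R^{N\times n})$ solve \eqref{eq:pde} in the sense of distributions, then
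\[
\int_\Omega|\nabla u|^r\le\Lambda_{p,r}\int_\Omega|f|^{\frac r{p-1}}.
\]
\end{enumerate}
\end{theorem}

For $\Omega=\B^2$ and $N=1$ the examples in (i) have the form $f=A(\nabla u)-\nabla^\perp v$, with $u,v$ piecewise affine and zero on the boundary. So the theorem contains the main result of \cite{S24}, extends it to $r=\bar q$, and shows that it extends no further. In (iii) we do not assume that $u$ has finite energy.

To our knowledge, the best constant was not known for any $p\ne2$ and $r>\bar q$, apart from $r=p$. For $p=2$ the problem is linear, and it is related to the sharp inequalities of Choi \cite{C92} and Ba\~nuelos--Os\c{e}kowski \cite{BO12}.

Our second result evaluates \eqref{eq:Lambda} at the two ends of the range $(\bar q,\infty)$.

\begin{theorem}\label{th:ends}
\begin{enumerate}
\item[(i)] Let $p\ne2$. There is $r_1\in(\bar q,p)$ such that for $\bar q<r<r_1$
\begin{equation}\label{eq:onevar}
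\Lambda_{p,r}^{1/\sigma}=\max_{1\le t\le1/\gamma}\ \frac{G_r(t)}{rt-1-(t-1)^{p-1}(1-\gamma t)},
\end{equation}
where $G_r(t):=\big(rt-1+(t-1)^r\big)^{1/\sigma}\big(rt-1+(1-\gamma t)^{\sigma'}\big)^{1/\sigma'}$. The supremum in \eqref{eq:qbar} is attained at a unique point $b_*$, and with $t_*:=1+1/b_*$ we have
\[
\lim_{r\downarrow\bar q}\,(r-\bar q)\,\Lambda_{p,r}^{1/\sigma}=\frac{G_{\bar q}(t_*)}{t_*\,(1+b_*^{1-p})}.
\]
\item[(ii)] For every $p>1$,
\[
\lim_{r\to\infty}\frac{\Lambda_{p,r}^{1/\sigma}}r=\frac1{2\min\{p-1,\sqrt{p-1}\}}.
\]
\end{enumerate}
\end{theorem}

The lower bound comes from staircase laminates. These were introduced by Faraco \cite{F03}, used for sharp constants in \cite{BSV13}, and adapted to the $p$-Laplacian in \cite{CT22,S24}. In contrast to \cite{S24}, we allow non-diagonal matrices.

For the upper bound we use the $L^2$-projection onto maps with $|\nabla w|\le1$. This is the key tool in the recent computation of the norm of the Beurling--Ahlfors transform \cite{A26}. Our new ingredients are the coupling of infinitely many such projections through a second order difference equation, and a duality argument which shows that the resulting test function is optimal.

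\subsection*{Outline}
Section~\ref{s:laminates} recalls laminates, and Section~\ref{s:lower} proves Theorem~\ref{th:main}(i). In Section~\ref{s:test} we construct a test function which reduces \eqref{eq:cz} to a minimization problem for measures in the plane. In Section~\ref{s:planar} we show that the optimality conditions of that problem yield \eqref{eq:constraints}. The proofs of the two theorems are completed in Sections~\ref{s:main} and~\ref{s:ends}.

\section{Laminates of finite order}\label{s:laminates}

Let $\nabla^\perp=(-\partial_2,\partial_1)$. We identify the gradient of a map $(u,v):\R^2\to\R^2$ with the pair $(E,B)=(\nabla u,\nabla^\perp v)\in\R^2\times\R^2$. Its determinant is $-E\cdot B$. Hence $(E,B)$ has rank at most one if and only if $E\cdot B=0$.

\begin{definition}
Let $\sum_i\alpha_i\delta_{U_i}$ be a finitely supported probability measure on $\R^2\times\R^2$, where the $U_i$ need not be distinct. An elementary splitting replaces one $\delta_{U_i}$ by $\lambda\delta_{U'}+(1-\lambda)\delta_{U''}$, where $\lambda\in[0,1]$, $U_i=\lambda U'+(1-\lambda)U''$, and $U'-U''$ has rank at most one. A laminate of finite order with barycenter $U$ is a measure obtained from $\delta_U$ by finitely many elementary splittings.
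\end{definition}

We use the following result of M\"uller and \v Sver\'ak \cite[Lemma 3.2]{MS03}, see also \cite[Section 4]{CT22}.

\begin{proposition}\label{pr:MS}
Let $\mu$ be a laminate of finite order with barycenter $0$. For every sufficiently small $\delta>0$ there are piecewise affine Lipschitz functions $u,v$ on $\B^2$, vanishing on $\partial\B^2$, such that
\[
\big|\{x\in\B^2:|(\nabla u,\nabla^\perp v)(x)-U|<\delta\}\big|=\mu(\{U\})\,|\B^2|\qquad\text{for every atom $U$ of $\mu$}.
\]
\end{proposition}

In particular, if $\Phi$ is continuous and $\int\Phi\,d\mu>0$, then $\int_{\B^2}\Phi(\nabla u,\nabla^\perp v)>0$ for small $\delta$.

\section{Construction of a laminate}\label{s:lower}

Fix $0<\Lambda<\Lambda_{p,r}$ and set
\[
\Phi(E,B):=|E|^r-\Lambda|A(E)-B|^\sigma,\qquad S_t(E,B):=(tE,t^{p-1}B)\quad(t>0).
\]
The linear map $S_t$ preserves the condition $E\cdot B=0$, and $\Phi\circ S_t=t^r\Phi$.

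\begin{proposition}\label{pr:laminate}
There is a laminate of finite order $\mu$ with barycenter $0$ and $\int\Phi\,d\mu>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:Lambda} there are parameters satisfying \eqref{eq:constraints} with
\[
I:=\sum_{i=1}^m\lambda_i\,\Phi\big(\e-\xi^i,\kappa(\e-\eta^i)\big)>0.
\]
Distribute each weight $\lambda_i$ equally between $(\xi^i,\eta^i)$ and its mirror image in the axis $\R\e$. This does not change $I$. So we may assume that $\sum\lambda_i\xi^i=\frac1r\e$ and $\sum\lambda_i\eta^i=\frac{p-1}r\e$.

For small $h>0$ put $t:=1+h/r$ and $\vartheta:=\frac{t^{p-1}-1}{(p-1)(t-1)}=1+O(h)$. Let
\[
D_i:=(\xi^i,\vartheta\kappa\eta^i),\qquad U_0:=(\e,\kappa\e),\qquad U_i:=U_{i-1}+h\lambda_iD_i.
\]
Then $U_m=S_tU_0$, each $D_i$ has rank at most one, and
\[
U_{i-1}=\frac{h\lambda_i}{1+h\lambda_i}(U_{i-1}-D_i)+\frac1{1+h\lambda_i}U_i.
\]
Thus $m$ elementary splittings turn $\delta_{U_0}$ into
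\[
\sum_{i=1}^m\alpha_i\delta_{U_{i-1}-D_i}+\beta\delta_{S_tU_0},\qquad\alpha_i=h\lambda_i+O(h^2),\qquad\beta=1-h+O(h^2).
\]
Note that $\beta t^r=1+O(h^2)$. We split the last term in the same way, after applying $S_t$, and continue for $k:=\lceil K/h\rceil$ rounds in total, where $K>0$ is fixed. The integral of $\Phi$ against the resulting laminate is
\[
\sum_{j=0}^{k-1}(\beta t^r)^j\sum_{i=1}^m\alpha_i\Phi(U_{i-1}-D_i)+(\beta t^r)^k\Phi(U_0)\ \xrightarrow{h\to0}\ KI+\Phi(U_0).
\]
Finally, $\delta_0$ splits into $\frac12\sum_\pm\delta_{(\pm\e,0)}$ and then into $\frac14\sum_{\pm,\pm}\delta_{(\pm\e,\pm\kappa\e)}$. Replace the term $\delta_{U_0}$ in this sum by the laminate above. We conclude by choosing first $K$ large and then $h$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
We may assume $N=1$, since further components can be set to zero. Propositions~\ref{pr:MS} and~\ref{pr:laminate} give Lipschitz functions $u,v$, which we extend by zero to $\R^2$, with $\int\Phi(\nabla u,\nabla^\perp v)>0$.

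If $n=2$, let $\tilde u:=u$ and $B:=\nabla^\perp v$. If $n\ge3$, write $x=(x',x'')\in\R^2\times\R^{n-2}$ and set
\[
\zeta(x''):=\min\{1,(R+1-|x''|)_+\},\qquad\tilde u:=\zeta(x'')u(x'),\qquad B:=\big(\zeta(x'')\nabla^\perp v(x'),0\big).
\]
Then $\int_{\R^n}\Phi(\nabla\tilde u,B)\ge cR^{n-2}-CR^{n-3}>0$ for large $R$. In both cases $\div B=0$, and $\tilde u,B$ have compact support. After a translation and a dilation we may assume that they vanish outside $\Omega$. Then $\tilde u$ and $f:=A(\nabla\tilde u)-B$ solve \eqref{eq:pde} and violate \eqref{eq:cz}.
\end{proof}

\section{Construction of a test function}\label{s:test}

In this section and the next we assume $r\ne p$, that is, $\gamma\ne1$. For elements $E,P$ of a vector space let
\[
\omega_{E,P}(s):=\frac{e^{\gamma s}P-\gamma e^sE}{1-\gamma},\qquad s\in\R.
\]
Then
\begin{equation}\label{eq:omega}
\omega_{E,P}(s)=e^{\gamma s}\omega_{E,P}(0)+a(s)E,\qquad a(s):=\gamma\,\frac{e^{\gamma s}-e^s}{1-\gamma}.
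\end{equation}
For $s<0$ we have $a(s)>0$. Since $(e^{\gamma s}+a(s))'=a(s)$, it follows that
\begin{equation}\label{eq:a}
e^{\gamma s}+a(s)\le1\qquad\text{for }s\le0.
\end{equation}

For $\xi=(\xi_1,\xi_2)\in\R^2$ we put
\[
E_\xi:=\e-\xi,\qquad P_\xi:=\e-\gamma\xi,\qquad\omega_\xi:=\omega_{E_\xi,P_\xi},\qquad J(\xi):=1-r\xi_1.
\]
Thus $\omega_\xi(0)=\e$ and $\omega_\xi'(0)=\gamma\xi$. By \eqref{eq:omega} and \eqref{eq:a}, the set
\[
\cK:=\{\xi\in\R^2:|\omega_\xi(s)|\le1\text{ for all }s\le0\}
\]
is compact and contains $0$ and $\e$. Let $\cM$ be the set of probability measures $\nu$ on $\cK$ with $\int J\,d\nu\ge0$. Define
\[
X(\nu):=\int|E_\xi|^r\,d\nu,\qquad Y(\nu):=\int|P_\xi|^{\sigma'}d\nu,\qquad Z(\nu):=\int A(E_\xi)\cdot P_\xi\,d\nu.
\]
For $\nu\in\cM$ we have $\int\xi_1\,d\nu\le1/r$, and so
\begin{equation}\label{eq:means}
\int|E_\xi|\,d\nu\ge1-\frac1r,\qquad\int|P_\xi|\,d\nu\ge\frac{p-1}r.
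\end{equation}
Since $\cM$ is weakly compact, the following minimum is therefore attained:
\begin{equation}\label{eq:theta}
\theta:=\min_{\nu\in\cM}\cR(\nu),\qquad\cR:=\frac Z{X^{1/\sigma}\,Y^{1/\sigma'}}.
\end{equation}

For the rest of this section $\Omega$ is smooth, bounded and convex, and $\lip_0$ denotes the space of Lipschitz maps $\overline\Omega\to\R^N$ which vanish on $\partial\Omega$. Our goal is the following.

\begin{proposition}\label{pr:test}
For every $u\in\lip_0\setminus\{0\}$,
\[
\sup_{\varphi\in\lip_0\setminus\{0\}}\frac{\int_\Omega A(\nabla u)\cdot\nabla\varphi}{\|\nabla u\|_{L^r}^{p-1}\,\|\nabla\varphi\|_{L^{\sigma'}}}\ge\theta.
\]
\end{proposition}

Let $\cC:=\{w\in\lip_0:|\nabla w|\le1\text{ a.e.}\}$. This is a compact convex subset of $L^2$. For periodic scalar functions the next lemma is in \cite[Section 2]{A26}, and a vector-valued periodic version is in \cite[Section 2.1]{D26}. We need Dirichlet boundary conditions, so we give a proof.

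\begin{lemma}\label{la:proj}
Let $w\in\cC$ and $g\in\lip_0$ satisfy $\int_\Omega g\cdot(z-w)\le0$ for all $z\in\cC$. Then
\begin{enumerate}
\item[(a)] $\nabla g=0$ a.e.\ on $\{|\nabla w|<1\}$;
\item[(b)] $\int_\Omega\nabla w\cdot\nabla g\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\nabla g=0$ a.e.\ on $\{g=0\}$, it suffices to show that $g$ vanishes at every point of $\Omega$ where $w$ is differentiable and $|\nabla w|<1$. Assume that this point is the origin. Let $\ell$ be the affine map tangent to $w$ there, and put $\delta:=1-|\nabla w(0)|$ and $k:=n+2$. Choose a cutoff $\chi\in C_c^\infty(\Omega,[0,1])$, equal to $1$ near $0$, on whose support $|\ell-w|\le\delta|x|/k$. For $v\in\R^N$ with $|v|=\delta/k$ and small $\eps>0$ set
\[
\zeta:=\chi(x)\,(1+|x|/\eps)^{-k},\qquad z:=w+\zeta\,(\ell-w+\eps v).
\]
We have $|\nabla\zeta|\le k\zeta/(\eps+|x|)+C\eps^k$, and therefore
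\[
|\nabla z|\le(1-\zeta)+\zeta(1-\delta)+\frac\delta k(|x|+\eps)|\nabla\zeta|\le1+C'\eps^k.
\]
So $z/(1+C'\eps^k)\in\cC$, and the hypothesis gives $\int g\cdot(z-w)\le C''\eps^{n+2}$. Divide by $\eps^{n+1}$, substitute $x=\eps y$, and let $\eps\to0$. The integrand is dominated by a multiple of $(1+|y|)^{-n-1}$, and we obtain
\[
g(0)\cdot v\int_{\R^n}(1+|y|)^{-k}\,dy\le0.
\]
The direction of $v$ is arbitrary, so $g(0)=0$.

(b) Let $z_\eps\in C^2(\overline\Omega,\R^N)$ solve $z_\eps-\eps\Delta z_\eps=w$ with zero boundary values. We claim that $z_\eps\in\cC$.

Let $x_0\in\partial\Omega$, and let $d$ be the distance to the tangent plane at $x_0$. By convexity $d$ is affine on $\Omega$, and $|w|\le d$. The maximum principle, applied to $v\cdot z_\eps-d$ for unit vectors $v$, gives $|z_\eps|\le d$. The tangential derivatives of $z_\eps$ vanish at $x_0$, so $|\nabla z_\eps(x_0)|\le1$. Now let $V$ be a constant matrix with $|V|=1$. Then $(1-\eps\Delta)(V\cdot\nabla z_\eps)\le1$ weakly in $\Omega$, and $V\cdot\nabla z_\eps\le1$ on $\partial\Omega$. Hence $V\cdot\nabla z_\eps\le1$ in $\Omega$, which proves the claim.

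The hypothesis now gives $0\ge\int g\cdot(z_\eps-w)=-\eps\int\nabla g\cdot\nabla z_\eps$. As $\eps\to0$ we have $z_\eps\to w$ in $L^2$ with bounded gradients. So $\nabla z_\eps\rightharpoonup\nabla w$ in $L^2$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:test}]
By homogeneity we may assume $|\nabla u|\le1$. Fix $h\in(0,1)$, put $\tau:=e^h$, and consider the difference operator
\[
(Lw)_j:=w_{j+1}-(\tau+\tau^\gamma)w_j+\tau^{1+\gamma}w_{j-1}.
\]
It annihilates every sequence of the form $j\mapsto\omega_{E,P}(jh)$.

\emph{Step 1: the test function.} Given $(w_j)_{j\ge0}\in\cC^{\mathbb N_0}$, define
\[
\varphi:=\gamma u+(1-\gamma)w_0,\qquad w_j:=\omega_{u,\varphi}(jh)\quad\text{for }j<0.
\]
The second formula also holds for $j=0$. By \eqref{eq:omega} and \eqref{eq:a} we have $w_j\in\cC$ for $j<0$ as well.

Let $\Pi$ be the $L^2$-projection onto $\cC$. The set $\cC^{\mathbb N_0}$ is convex, and it is compact for the norm $\sum_{j\ge0}2^{-j}\|w_j\|_{L^2}$. The map $(w_j)_{j\ge0}\mapsto\big(\Pi(w_j+(Lw)_j)\big)_{j\ge0}$ sends this set continuously into itself. By Schauder's theorem it has a fixed point, which we use from now on. For every $j\ge0$, Lemma~\ref{la:proj} applies to $w=w_j$ and $g=(Lw)_j$. Write $W_j:=\nabla w_j$. Part (b) of the lemma gives
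\begin{equation}\label{eq:S}
\int_\Omega S\ge0,\qquad\text{where }S:=\sum_{j\ge0}\tau^{-rj}\,W_j\cdot(LW)_j.
\end{equation}

\emph{Step 2: the first contact.} We work at a fixed $x\in\Omega$ outside a null set, and write $E:=\nabla u(x)$ and $P:=\nabla\varphi(x)$. By part (a) of the lemma, $(LW)_j=0$ whenever $|W_j|<1$. Let $m$ be the least $j\ge0$ with $|W_j|=1$, and let $T:=\tau^{-m}$. Solving the recursion gives
\[
W_j=\omega_{E,P}(jh)\qquad\text{for all }j\le m.
\]
If there is no such $m$, then $\omega_{E,P}(jh)$ stays bounded as $j\to\infty$. In that case $E=P=0$ and $S=0$, and we set $T:=0$.

If $T>0$, let $\Xi:=W_m-E/T$. Then $P/T^\gamma=W_m-\gamma\Xi$. Define $\xi=\xi(x)\in\R^2$ by $\xi_1:=\Xi\cdot W_m$ and $\xi_2:=|\Xi-\xi_1W_m|$. There is a linear isometry $\R^2\to\R^{N\times n}$ which sends $\e$ to $W_m$ and $\xi$ to $\Xi$. Hence
\begin{equation}\label{eq:transfer}
|E|^r=T^r|E_\xi|^r,\qquad|P|^{\sigma'}=T^r|P_\xi|^{\sigma'},\qquad A(E)\cdot P=T^rA(E_\xi)\cdot P_\xi,
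\end{equation}
and $|\omega_\xi(-jh)|=|W_{m-j}|$ for $j\ge0$. In particular $\xi$ belongs to
\[
\cK_h:=\{\xi\in\R^2:|\omega_\xi(-jh)|\le1\text{ for all }j\in\mathbb N\}.
\]
One of the points $-jh$ lies in $[-2,-1]$. So by \eqref{eq:omega} the sets $\cK_h$ are bounded uniformly in $h$.

\emph{Step 3: a pointwise bound for $S$.} Let $T>0$ and $y_j:=|W_j|$. We have
\[
W_j\cdot(LW)_j\le(Ly)_j.
\]
If $y_j=1$, this is the Cauchy--Schwarz inequality. If $y_j<1$, then $(LW)_j=0$, and $(Ly)_j\ge0$ by the triangle inequality.

Put $d_j:=1-y_j\ge0$, so that $d_m=0$. Collecting the coefficients of each $d_j$, we find
\begin{align*}
S\le\sum_{j\ge m}\tau^{-rj}(Ly)_j={}&T^r\left(\frac{(\tau-1)(\tau^\gamma-1)}{1-\tau^{-r}}-\tau^{1+\gamma}d_{m-1}\right)\\
&-(\tau^r-\tau)(\tau^r-\tau^\gamma)\sum_{j>m}\tau^{-r(j+1)}d_j.
\end{align*}
The second line is nonpositive because $r>\max\{1,\gamma\}$. Moreover $d_{m-1}=1-|\omega_\xi(-h)|=\gamma h\xi_1+O(h^2)$. Therefore, with $C=C(p,r)$,
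\begin{equation}\label{eq:Sbound}
S\le\frac{\gamma h}r\,T^r\big(J(\xi)+Ch\big).
\end{equation}

\emph{Step 4: the limit $h\to0$.} Since $u\not\equiv0$, we have $\int_\Omega T^r>0$. Let $\nu_h$ be the image of the probability measure $T^r\,dx/\int_\Omega T^r$ under $x\mapsto\xi(x)$. It is supported in $\cK_h$, and $\int J\,d\nu_h\ge-Ch$ by \eqref{eq:S} and \eqref{eq:Sbound}.

Every limit of points of $\cK_h$ as $h\to0$ lies in $\cK$. So along a sequence $h\to0$ the measures $\nu_h$ converge weakly to some $\nu\in\cM$. By \eqref{eq:means} and \eqref{eq:transfer}, the corresponding $\varphi$ are eventually nonzero, and the quotient in the proposition equals $\cR(\nu_h)$. This converges to $\cR(\nu)\ge\theta$.
\end{proof}

\section{The minimization problem in the plane}\label{s:planar}

The next proposition connects the test function with the laminate.

\begin{proposition}\label{pr:dual}
If $r>\bar q$, then $\theta>0$ and $\theta^{-\sigma}\le\Lambda_{p,r}$.
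\end{proposition}

It follows from the four lemmas below. Set
\[
H_r(\xi):=A(E_\xi)\cdot P_\xi-J(\xi),\qquad M(\xi):=\big(A(\e)-A(\e-\xi)\big)\cdot\xi.
\]
Since $A$ is strictly monotone, $M(\xi)>0$ for $\xi\ne0$. The formula for $H_r$ makes sense for all real $r$, and
\begin{equation}\label{eq:affine}
H_r=H_{\tilde r}+(r-\tilde r)M.
\end{equation}

\begin{lemma}\label{la:positive}
Let $r\ge\bar q$. Then $H_r\ge0$ on $\{\xi_1\ge0\}$. Its only zeros there are $0$ and the points $(1+1/b)\e$ with $q(b)=r$. If $r>\bar q$, then $H_r>0$ on this half-plane away from $0$.
\end{lemma}

\begin{proof}
Recall that $r>\max\{p-1,1\}\ge p/2$. We have $H_r(\e)=r-1>0$. For $\xi\ne\e$ let $\rho:=|E_\xi|>0$ and $y:=1-\xi_1\in[-\rho,\min\{\rho,1\}]$. Since $P_\xi=\gamma E_\xi+(1-\gamma)\e$,
\[
H_r(\xi)=\gamma\rho^p+r-1+\big((1-\gamma)\rho^{p-2}-r\big)y.
\]
This is affine in $y$, so it suffices to look at the endpoints. At $y=-\rho$ the value is
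\begin{equation}\label{eq:left}
H_r\big((1+\rho)\e\big)=(1+\rho)(1+\rho^{p-1})\big(r-q(1/\rho)\big)\ge0.
\end{equation}
It is positive for $\rho=1$, because $q(1)=p/2$. The value at the right endpoint is $0$ for $\rho=1$, and it remains to show that it is positive for $\rho\ne1$.

For $\rho\ge1$ this value is $\gamma\rho^p+(1-\gamma)\rho^{p-2}-1$. Its derivative in $\rho$ is at least $(2r-p)\rho^{p-3}>0$.

For $\rho<1$ we use \eqref{eq:affine} with $\tilde r=\max\{p-1,1\}$. At $y=\rho$ we have
\[
H_{\tilde r}=\begin{cases}\rho^{p-1}-(p-1)\rho+p-2&\text{if }p\ge2,\\(2-p)\rho^p+(p-1)\rho^{p-1}-\rho&\text{if }p<2.\end{cases}
\]
Both expressions are nonnegative by the weighted arithmetic--geometric mean inequality. Hence $H_r>0$ at this point.
\end{proof}

\begin{lemma}\label{la:K}
Let $\cD:=\{\xi:\xi_1\ge0,\ \gamma|\xi|^2\le1\}$.
\begin{enumerate}
\item[(a)] $\cD\subset\cK\subset\{\xi_1\ge0\}$ and $\cK\cap\{\xi_1=0\}\subset\cD$.
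\item[(b)] If $\xi_1>0$ and $|\omega_\xi(s)|<1$ for all $s<0$, then $\xi$ is an interior point of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\frac d{ds}|\omega_\xi(s)|^2=2\gamma e^{(1+\gamma)s}\psi(s)$, where
\[
\psi(s):=\frac{e^{(\gamma-1)s}|P_\xi|^2-(1+\gamma)E_\xi\cdot P_\xi+\gamma e^{(1-\gamma)s}|E_\xi|^2}{(1-\gamma)^2}.
\]
The function $\psi$ is convex, with $\psi(0)=\xi_1$ and $\psi'(0)=\gamma|\xi|^2-1$. If $\xi\in\cD$, then $\psi\ge0$ on $(-\infty,0]$, so $\xi\in\cK$. If $\xi_1<0$, or if $\xi_1=0$ and $\gamma|\xi|^2>1$, then $\psi<0$ immediately to the left of $0$, so $\xi\notin\cK$. This proves (a).

For (b), choose $\delta>0$ such that $|\omega_{\tilde\xi}|$ is increasing on $[-\delta,0]$ for all $\tilde\xi$ near $\xi$. Since $\omega_\xi(s)\to0$ as $s\to-\infty$, we have $\sup_{s\le-\delta}|\omega_\xi(s)|<1$. Finally, $|\omega_{\tilde\xi}(s)-\omega_\xi(s)|\le|\tilde\xi-\xi|$ for $s\le0$, by \eqref{eq:omega} and \eqref{eq:a}. So $\tilde\xi\in\cK$ for all $\tilde\xi$ near $\xi$.
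\end{proof}

From now on let $r>\bar q$. For $\nu\in\cM\setminus\{\delta_0\}$ the two lemmas give $Z(\nu)\ge\int H_r\,d\nu>0$, while $Z(\delta_0)=1$. Hence $\theta>0$.

Fix a minimizer $\nu$ in \eqref{eq:theta}. Only four integrals of $\nu$ enter the problem, so by Carath\'eodory's theorem we may take $\nu$ finitely supported. With $X,Y,Z$ evaluated at $\nu$, define
\[
F(E,P):=A(E)\cdot P-\frac Z{\sigma X}|E|^r-\frac Z{\sigma'Y}|P|^{\sigma'},\qquad F[\xi]:=F(E_\xi,P_\xi).
\]
The function $F$ is invariant under simultaneous rotations of $E$ and $P$, and
\begin{equation}\label{eq:hom}
F(tE,t^\gamma P)=t^rF(E,P)\qquad\text{for }t>0.
\end{equation}

\begin{lemma}\label{la:multiplier}
We have $\int J\,d\nu=0$. There is $c>0$ such that $H(\xi):=F[\xi]-cJ(\xi)$ is nonnegative on $\cK$ and vanishes on the support of $\nu$.
\end{lemma}

\begin{proof}
By the definition of $F$ we have $\int F[\xi]\,d\nu=0$. For $\tilde\nu\in\cM$, the derivative of $\log\cR((1-t)\nu+t\tilde\nu)$ at $t=0$ equals $Z^{-1}\int F[\xi]\,d\tilde\nu$, and by minimality it is nonnegative. So the convex hull of $\{(J(\xi),F[\xi]):\xi\in\cK\}$ is disjoint from the quadrant $(0,\infty)\times(-\infty,0)$.

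Separating these sets gives $c_0,c\ge0$, not both zero, with $c_0F[\xi]\ge cJ(\xi)$ on $\cK$. Since $J(0)=1$ we have $c_0>0$, and we normalize $c_0=1$. Since $F[\e]<0$ we have $c>0$. The other assertions follow from $0=\int H\,d\nu+c\int J\,d\nu$, in which both terms are nonnegative.
\end{proof}

The next lemma produces the rank-one condition in \eqref{eq:constraints}. Put
\[
B_\xi:=\partial_PF(E_\xi,P_\xi)=A(E_\xi)-\frac ZY|P_\xi|^{\sigma'-2}P_\xi,\qquad\kappa:=\frac{cr(r-1)}{\gamma(\gamma-1)}\ne0.
\]

\begin{lemma}\label{la:contact}
Let $\xi\in\cK\setminus\{0\}$ and $H(\xi)=0$. Then $\nabla H(\xi)=0$ and $(B_\xi-\kappa\e)\cdot\xi=0$.
\end{lemma}

\begin{proof}
We first show that $\xi$ is an interior point of $\cK$, by checking the two conditions of Lemma~\ref{la:K}(b).

Suppose that $\xi=(0,y)$ with $y\ne0$. By Lemma~\ref{la:K}(a), $\gamma y^2\le1$. The vector
\[
V:=\big(1-\gamma y^2,\,-(1+\gamma)y\big)
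\]
satisfies $V_1\ge0$ and $V\cdot\xi<0$. So $\xi+tV\in\cD\subset\cK$ for small $t>0$. At the point $\xi$ one computes
\[
\partial_V|E_\xi|^2=-2|E_\xi|^2,\qquad\partial_V|P_\xi|^2=-2\gamma|P_\xi|^2,\qquad\partial_V(E_\xi\cdot P_\xi)=-(1+\gamma)E_\xi\cdot P_\xi.
\]
Hence $\partial_VF[\xi]=-rF[\xi]=-rc$, and $\partial_VH(\xi)=-rc+rc(1-\gamma y^2)<0$. This contradicts $H\ge0$ on $\cK$. Thus $\xi_1>0$.

Suppose next that $|\omega_\xi(s_0)|=1$ for some $s_0<0$. Let $O$ be the rotation with $O\omega_\xi(s_0)=\e$. The vectors $\tilde E:=e^{s_0}OE_\xi$ and $\tilde P:=e^{\gamma s_0}OP_\xi$ satisfy $\tilde P-\gamma\tilde E=(1-\gamma)\e$. So they equal $E_{\tilde\xi}$ and $P_{\tilde\xi}$ for some $\tilde\xi$, and $\omega_{\tilde\xi}(s)=O\omega_\xi(s+s_0)$. In particular $\tilde\xi\in\cK$. Also $|\omega_{\tilde\xi}|$ has a local maximum at $s=0$, which forces $\tilde\xi_1=0$. Now \eqref{eq:hom} gives
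\[
F[\xi]=e^{-rs_0}F[\tilde\xi]\ge e^{-rs_0}cJ(\tilde\xi)>c\ge cJ(\xi),
\]
which contradicts $H(\xi)=0$.

So $\xi$ is an interior minimum point of $H$. If $p<2$, then $\xi\ne\e$, because
\[
H(\e-t\e)-H(\e)=(1-\gamma)|t|^{p-2}t+O(|t|)
\]
changes sign at $t=0$. Hence, for every $p$, the function $F$ is differentiable at $(E_\xi,P_\xi)$, and $\nabla H(\xi)=0$. With $Q:=\partial_EF(E_\xi,P_\xi)$ this reads $Q+\gamma B_\xi=cr\e$. Differentiating \eqref{eq:hom} at $t=1$ and using $P_\xi=E_\xi+(1-\gamma)\xi$, we get
\[
cr(1-r\xi_1)=rF[\xi]=Q\cdot E_\xi+\gamma B_\xi\cdot P_\xi=cr(1-\xi_1)+\gamma(1-\gamma)B_\xi\cdot\xi.
\]
This is the identity $B_\xi\cdot\xi=\kappa\xi_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:dual}]
We have seen that $\theta>0$. Write $\nu=\sum_i\lambda_i\delta_{\xi^i}$ with $\lambda_i>0$, and define $\eta^i$ by $B_{\xi^i}=\kappa(\e-\eta^i)$. Lemma~\ref{la:contact} gives $\xi^i\cdot\eta^i=0$, and Lemma~\ref{la:multiplier} gives $\sum\lambda_i\xi^i\cdot\e=1/r$. By the definition of $B_\xi$ we have $\int B_\xi\cdot P_\xi\,d\nu=Z-Z=0$. Hence
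\[
0=\sum_i\lambda_i(\e-\eta^i)\cdot(\e-\gamma\xi^i)=1-\frac\gamma r-\sum_i\lambda_i\,\eta^i\cdot\e.
\]
Since $1-\gamma/r=(p-1)/r$, all conditions in \eqref{eq:constraints} hold. For these parameters the numerator in \eqref{eq:Lambda} is $X$, and the denominator is
\[
\int|A(E_\xi)-B_\xi|^\sigma\,d\nu=\Big(\frac ZY\Big)^\sigma Y=\theta^\sigma X.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:main}

Part (i) was proved in Section~\ref{s:lower}.

Assume first that $r\le\bar q$. The limits of $q$ at $0$ and at $\infty$ are $p-1$ and $1$, and both are less than $r$. So there is $b>0$ with $q(b)=r$. Take $m=2$, $\kappa=-b^{1-p}$ and
\begin{align*}
\lambda_1&=\frac{p-1}{r(1+b^{p-1})},&\xi^1&=0,&\eta^1&=(1+b^{p-1})\e,\\
\lambda_2&=\frac b{r(1+b)},&\xi^2&=(1+1/b)\e,&\eta^2&=0.
\end{align*}
Then \eqref{eq:constraints} holds and the denominator in \eqref{eq:Lambda} vanishes. Hence $\Lambda_{p,r}=\infty$.

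If $r=p$, testing \eqref{eq:pde} with $u$ gives \eqref{eq:cz} with $\Lambda=1$. By (i) this implies $\Lambda_{p,p}\le1$, and the choice $\kappa=0$ shows that $\Lambda_{p,p}=1$.

Finally let $r>\bar q$ and $r\ne p$, and let $u,f$ be as in (iii). We claim that
\begin{equation}\label{eq:final}
\theta\,\|\nabla u\|_{L^r(\Omega)}^{p-1}\le\|f\|_{L^\sigma(\Omega)}.
\end{equation}
Let $u_k\in C_c^\infty(\Omega,\R^N)$ converge to $u$ in $W^{1,r}$. Then $u_k$ solves \eqref{eq:pde} with datum $f+A(\nabla u_k)-A(\nabla u)$, which converges to $f$ in $L^\sigma$. So we may assume that $u$ is smooth, compactly supported and not identically zero. Choose a smooth convex domain $\Omega'\Subset\Omega$ containing its support. Every Lipschitz map $\varphi$ on $\overline{\Omega'}$ with zero boundary values satisfies
\[
\int_{\Omega'}A(\nabla u)\cdot\nabla\varphi=\int_{\Omega'}f\cdot\nabla\varphi\le\|f\|_{L^\sigma}\|\nabla\varphi\|_{L^{\sigma'}}.
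\]
Proposition~\ref{pr:test}, applied on $\Omega'$, now gives \eqref{eq:final}.

Since $\theta>0$, this means that \eqref{eq:cz} holds with $\Lambda=\theta^{-\sigma}$. By (i) we get $\Lambda_{p,r}\le\theta^{-\sigma}$, and Proposition~\ref{pr:dual} is the reverse inequality. Hence
\begin{equation}\label{eq:equal}
\Lambda_{p,r}^{1/\sigma}=\frac1\theta<\infty.
\end{equation}
This proves (ii) and (iii).\qed

\section{Proof of Theorem~\ref{th:ends}}\label{s:ends}

By \eqref{eq:equal} we have to compute $\theta$. Let $\mathcal Q(\xi):=(p-1)\xi_1^2+\xi_2^2$. The function $H_p(\xi)=|\e-\xi|^p-1+p\xi_1$ is nonnegative, and near $\xi=0$
\begin{equation}\label{eq:taylor}
M=\mathcal Q+O(|\xi|^3),\qquad H_p=\tfrac p2\mathcal Q+O(|\xi|^3).
\end{equation}

\begin{proof}[Proof of (i)]
Since $p\ne2$, we have $\bar q>\max\{p-1,1\}$ by \cite[Lemma 3.1]{S24}. So the supremum in \eqref{eq:qbar} is attained at some $b_*$, and $\bar q<p$. With $b=e^{2x}$,
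\[
bq'(b)=\frac{g(x)^2-(p-1)^2}{4\cosh^2((p-1)x)},\qquad g(x):=\frac{\cosh((p-1)x)}{\cosh x}.
\]
The function $g$ is even, $g(0)\ne p-1$, and $g'(x)\ne0$ for $x\ne0$. So the only critical points of $q$ are $b_*$ and $1/b_*$, and they are nondegenerate. Since $q(b)+q(1/b)=p<2\bar q$, the maximizer is unique.

By Lemma~\ref{la:positive}, the zeros of $H_{\bar q}$ in $\{\xi_1\ge0\}$ are $0$ and $t_*\e$. Its Hessian is positive definite at both points. At $0$ this follows from \eqref{eq:affine}, \eqref{eq:taylor} and $\bar q>p/2$. Near $t_*\e$, in the notation of the proof of Lemma~\ref{la:positive}, $H_{\bar q}$ is the sum of \eqref{eq:left} and a positive multiple of $y+\rho=\xi_2^2/(\rho-y)$. So there it follows from $q''(b_*)<0$.

Let $\bar q<r<p$ and $1\le t\le1/\gamma$. Then $\omega_{t\e}(s)$ is a convex combination of $e^{\gamma s}\e$ and $e^s\e$. Hence $t\e\in\cK$ and
\[
\nu_t:=\Big(1-\frac1{rt}\Big)\delta_0+\frac1{rt}\delta_{t\e}\in\cM,\qquad\cR(\nu_t)=\frac{H_r(t\e)}{G_r(t)}.
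\]
Here $H_r(t\e)=rt-1-(t-1)^{p-1}(1-\gamma t)$. At $(r,t)=(\bar q,t_*)$ this expression vanishes, which forces $\gamma t_*<1$. So $t_*$ lies in the interior of $[1,1/\gamma]$ for $r$ near $\bar q$, and $0<\theta\le\cR(\nu_{t_*})\to0$ as $r\downarrow\bar q$.

Now take $\nu,c,H$ from Section~\ref{s:planar} and let $r\downarrow\bar q$. The sets $\cK$ stay bounded, so $X$ and $Y$ are bounded above, and they are bounded below by \eqref{eq:means}. Hence $\int H_r\,d\nu=Z\to0$, and $\nu$ concentrates at $\{0,t_*\e\}$. Since $\int\xi_1\,d\nu=1/r<1<t_*$, some atom of $\nu$ tends to $0$. At that atom $F[\xi]=cJ(\xi)$, and so $c\to1$. Consequently $H\to H_{\bar q}$ locally uniformly, and in $C^2$ near $0$ and near $t_*\e$.

For $r$ close to $\bar q$, the zeros of $H$ in $\cK$ therefore lie in two small discs around $0$ and $t_*\e$, on which $H$ is strictly convex. The first disc contains at most one of these zeros, because it meets $\cK$ in a half-disc on which $H\ge0$. So does the second, because there they are critical points by Lemma~\ref{la:contact}. Since $H$ and $\cK$ are symmetric under $\xi_2\mapsto-\xi_2$, all atoms of $\nu$ lie on $\R\e$. One of them is $0$. Otherwise all $\eta^i$ in the proof of Proposition~\ref{pr:dual} would be orthogonal to $\e$, contrary to \eqref{eq:constraints}.

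Thus $\nu=\nu_{t(r)}$ with $t(r)\to t_*$, which proves \eqref{eq:onevar}. By \eqref{eq:left},
\[
H_r(t\e)\ge t\big(1+(t-1)^{p-1}\big)(r-\bar q),
\]
with equality at $t=t_*$. Together with $\theta=\cR(\nu_{t(r)})\le\cR(\nu_{t_*})$, this gives the stated limit.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\beta:=\min\{p-1,\sqrt{p-1}\}$. We show that $\gamma\theta\to2\beta$ as $r\to\infty$.

Taking $s=-\gamma^{-1/2}$ in \eqref{eq:omega} gives $|E_\xi|\le1+o(1)$ on $\cK$, and hence $|P_\xi|\le Cr$ on $\cK$. By \eqref{eq:means} it follows that $X^{1/\sigma}\to1$ and
\[
\int|P_\xi|\,d\nu\le Y^{1/\sigma'}\le(Cr^2)^{1/\sigma}\int|P_\xi|\,d\nu.
\]
Therefore, uniformly in $\nu\in\cM$,
\begin{equation}\label{eq:Rlarge}
\cR(\nu)=(1+o(1))\,\frac{Z(\nu)}{\int|P_\xi|\,d\nu}.
\end{equation}

For the upper bound, take $\nu=\frac12(\delta_0+\delta_{2\e/r})$ if $p\le2$, and $\nu=\delta_{(1,\sqrt{p-1})/r}$ if $p>2$. For large $r$ these measures are supported in $\cD$, and $\int J\,d\nu=0$. By \eqref{eq:affine} and \eqref{eq:taylor}, $\gamma Z(\nu)\to2(p-1)$ in both cases. The integral $\int|P_\xi|\,d\nu$ tends to $1$ in the first case and to $\sqrt{p-1}$ in the second. Hence $\limsup\gamma\theta\le2\beta$.

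For the lower bound fix $\eps\in(0,1)$. Since $\gamma\xi=\e-P_\xi$,
\begin{align*}
\gamma^2\mathcal Q(\xi)&\ge(p-1)(1-2P_\xi\cdot\e)+\min\{p-1,1\}|P_\xi|^2\\
&\ge(p-1)(\eps-2P_\xi\cdot\e)+2\beta\sqrt{1-\eps}\,|P_\xi|=:\Psi(\xi).
\end{align*}
We claim that $\gamma H_r\ge(1-\eps)\Psi$ on $\cK$ for large $r$. By \eqref{eq:affine} we have $H_r\ge(\gamma-1)M$. On a small disc around $0$, depending only on $p$ and $\eps$, the claim then follows from \eqref{eq:taylor}. On the rest of $\cK$, $\gamma H_r$ is at least a positive constant times $\gamma^2$, while $\Psi=O(\gamma)$.

Now $P_\xi\cdot\e=\frac{p-1}r+\frac\gamma rJ(\xi)$. So for $\nu\in\cM$ and large $r$,
\begin{align*}
\gamma Z(\nu)=\gamma\int(J+H_r)\,d\nu\ge{}&\big(\gamma-2(p-1)\big)\int J\,d\nu+(1-\eps)(p-1)\Big(\eps-\frac{2(p-1)}r\Big)\\
&+2\beta(1-\eps)^{3/2}\int|P_\xi|\,d\nu.
\end{align*}
The first two terms on the right are nonnegative for large $r$. By \eqref{eq:Rlarge} we get $\liminf\gamma\theta\ge2\beta(1-\eps)^{3/2}$, and we let $\eps\to0$.
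\end{proof}

\begin{thebibliography}{99}

\bibitem{A26} A.~Agazzi, K.~Astala, R.~Ba\~nuelos, et al. Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform. arXiv:2609.28311, 2026.

\bibitem{BO12} R.~Ba\~nuelos and A.~Os\c{e}kowski. Martingales and sharp bounds for Fourier multipliers. \emph{Ann. Acad. Sci. Fenn. Math.}, 37:251--263, 2012.

\bibitem{BSV13} N.~Boros, L.~Sz\'ekelyhidi, Jr., and A.~Volberg. Laminates meet Burkholder functions. \emph{J. Math. Pures Appl.}, 100:687--700, 2013.

\bibitem{C92} K.~P. Choi. A sharp inequality for martingale transforms and the unconditional basis constant of a monotone basis in $L^p(0,1)$. \emph{Trans. Amer. Math. Soc.}, 330:509--529, 1992.

\bibitem{CT22} M.~Colombo and R.~Tione. Non-classical solutions of the $p$-Laplace equation. arXiv:2201.07484, 2022.

\bibitem{DM93} E.~DiBenedetto and J.~Manfredi. On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems. \emph{Amer. J. Math.}, 115:1107--1134, 1993.

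\bibitem{F03} D.~Faraco. Milton's conjecture on the regularity of solutions to isotropic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20:889--909, 2003.

\bibitem{I83} T.~Iwaniec. Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators. \emph{Studia Math.}, 75:293--312, 1983.

\bibitem{IS94} T.~Iwaniec and C.~Sbordone. Weak minima of variational integrals. \emph{J. Reine Angew. Math.}, 454:143--161, 1994.

\bibitem{KZ01} J.~Kinnunen and S.~Zhou. A boundary estimate for nonlinear equations with discontinuous coefficients. \emph{Differential Integral Equations}, 14:475--492, 2001.

\bibitem{MS03} S.~M\"uller and V.~\v Sver\'ak. Convex integration for Lipschitz mappings and counterexamples to regularity. \emph{Ann. of Math. (2)}, 157:715--742, 2003.

\bibitem{S24} A.~Schikorra. Failure of $L^r$-Calder\'on--Zygmund estimates for the $p$-Laplace equation for small $r$. arXiv:2408.03546, 2024.

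\bibitem{SV26} A.~Schikorra and A.~Vincent. Calder\'on--Zygmund estimates and their failure for PDE with linear growth. arXiv:2611.15636, 2026.

\bibitem{D26} \emph{Sharp higher integrability and extremal distributions for mappings of bounded distortion}. Preprint, arXiv:2612.42134.

\end{thebibliography}

\end{document}
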